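\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\m}{^{(m)}}

\begin{document}

\title[Stark operators for interacting particles]
{Absolutely continuous spectrum of Stark operators for interacting particles in a nondecaying potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ particles with Coulomb or other pair interactions in a constant electric field and a bounded background potential with H\"older continuous gradient. The background may be periodic or almost periodic in any dimension, or arbitrary on the line. For every $N$, every nonzero field and all coupling strengths, we prove that the spectrum is purely absolutely continuous and fills the real axis, and that each particle is asymptotically accelerated at the free rate. For smooth periodic backgrounds and almost every field we also prove asymptotic completeness.
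\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

This paper is about $N$ interacting particles which move through an infinite medium under a constant electric field $\cE\in\R^d\setminus\{0\}$. Their Hamiltonian on $L^2(\R^{dN})$ is
\begin{equation}\label{HN}
H_N=\sum_{j=1}^N\Big(-\tfrac12\Delta_j-\cE\cdot r_j+U(r_j)\Big)+\sum_{i<j}w(r_i-r_j),
\end{equation}
where $U$ is the potential of the medium and $w$ is the pair interaction. The basic question is whether the medium can hold the particles back. In a weak field, a classical particle may stay forever in a well of $U$. A quantum particle can tunnel, but this alone does not settle the matter. On the lattice $\mathbb Z$, for instance, $N$ interacting particles in a linear potential have pure point spectrum, by a recent theorem of De Roeck, Hannani, Lerose and Vandenbosch \cite{DHLV}.

For one particle on the line the answer is known. Walter \cite{Wa} and Bentosela et al.\ \cite{Ben} showed that the spectrum is purely absolutely continuous if $U$ has two bounded derivatives. Kiselev \cite{Ki} proved that the absolutely continuous spectrum fills the axis if $U$ and $U'$ are bounded and $U'$ is H\"older continuous. Christ and Kiselev \cite{CK} excluded singular spectrum in this class, and identified $C^{1/2}$ as the threshold for the presence of absolutely continuous spectrum. Periodic potentials are studied further in \cite{Je,ABDN,Pe,FL}. Behind all these works is the fact that a particle far down the field is fast, so that the force $U'$ averages out.

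For several particles this fails. The energy gained from the field may be carried by one particle while another sits in a well, or it may go into motion along a crystal plane. The many-body theory of the Stark effect, developed by Sigal \cite{Si}, Skibsted \cite{Sk}, Herbst, M\o ller and Skibsted \cite{HMS} and others, assumes that the forces decay at infinity. Sahbani's multidimensional theorem \cite{Sa2} allows nondecaying potentials, but requires the opposing force to be weaker than the field at infinity, which excludes a lattice of wells. To our knowledge, even the absence of eigenvalues has been open for two interacting particles on the line, with $U(r)=\cos r$ and a weak field.

In the first part of this work we prove that $H_N$ has purely absolutely continuous spectrum equal to $\R$, and that the momentum of each particle is $\cE t+o(t)$. The background has the smoothness considered in \cite{Ki}. It may be periodic or almost periodic in any dimension, and for $d=1$ no structure at all is required. The interaction may be singular, of either sign, and may decay arbitrarily slowly. No parameter is assumed small, and no direction of the field is excluded. Thus the localization of \cite{DHLV} does not survive in the continuum, and multiparticle Anderson localization on the line (see \cite{FW}) is destroyed by any field when the disorder is bounded and has this smoothness.

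The proof is an induction on the dimension of the configuration space. When the system moves fast in some direction, it sees the potential averaged in that direction, and one dimension separates. This shows that the medium exerts no mean force on fast states. To exclude slow states we carry exponential weights through the same induction, and then raise the exponent until a Carleman inequality applies. Several ingredients are borrowed. The commutator method is Mourre's \cite{Mo}, with the conjugate operator used in \cite{Ben}. Induction over subsystems goes back to \cite{PSS}. Raising the exponent is the idea of Froese and Herbst \cite{FH}, applied to Stark operators in \cite{HMS}, and the absence of eigenvalues for Stark operators goes back to Avron and Herbst \cite{AH}. Singular interactions are handled by Kato smoothness \cite{Ka,IO}. What is added here is an estimate, uniform in the energy, that is inherited by directional averages and needs no compactness in the directions transverse to the field.

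In the second part we take $U$ smooth and periodic. For almost every field, and for every field along a lattice vector, we show that the dynamics is asymptotically that of the system with $U$ averaged along the field. For almost every field this average is a constant, so the crystal eventually becomes invisible to every state. For $N=d=1$ this is a theorem of Jensen \cite{Je}.

Our results do not cover point nuclei, which are allowed in \cite{Si,HMS}, or typical Anderson potentials in dimension $d\ge2$. The estimates are not uniform in $N$.

\section{Perturbations with uniform means}

Consider on $L^2(\R^n)$ the operator
\[
H=\tfrac12p^2-F\cdot x+V(x)+W(x),\qquad p=-i\nabla,\quad F\ne0 .
\]
We use coordinates $x=(x_1,y)$ in which $F=fe_1$, $f>0$. Sobolev spaces are denoted by $\cH^s$, and inner products are linear in the second argument.

A function $g$ has a \emph{uniform mean} in the direction of a unit vector $\theta$ if $L^{-1}\int_0^Lg(x+s\theta)\,ds$ converges uniformly in $x$ as $L\to\infty$. Let $\cM(\R^n)$ be the space of real bounded $C^1$ functions whose gradient is bounded, is uniformly H\"older continuous with some positive exponent, and has a uniform mean in every direction. The last condition holds if the gradient is almost periodic or tends to zero at infinity. It always holds if $n=1$, because the integral of the derivative of a bounded function is bounded. The classes $\cM$ are preserved by composition with linear maps $\R^n\to\R^d$.

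By an \emph{interaction} we mean a finite sum $W(x)=\sum_lw_l(\pi_lx)$, where $\pi_l$ is the orthogonal projection onto a nonzero subspace $X_l\perp F$, and $w_l$ is real with
\[
w_l\in L^{q_l}(X_l)+C_0(X_l),\qquad 1\le q_l<\infty,\quad 2q_l>\dim X_l .
\]
Here $C_0$ denotes continuous functions vanishing at infinity. The form sum $K=\frac12p_y^2+W$ is self-adjoint and bounded below. With $h=\frac12p_1^2-fx_1$, we define $H$ as the generator of $e^{-ith}\otimes e^{-itK}$ plus the bounded operator $V$.

\begin{theorem}\label{main}
Let $V\in\cM(\R^n)$ and let $W$ be an interaction. Then the spectrum of $H$ is purely absolutely continuous and equals $\R$. Moreover, as $t\to\pm\infty$,
\begin{align}
\|e^{itH}p_1e^{-itH}-p_1-ft\|&=o(t),\label{N1}\\
\|(p-Ft)e^{-itH}\psi\|&=o(t)\qquad\text{for every }\psi\in\cH^1.\label{N2}
\end{align}
\end{theorem}

Take $n=dN$, $F=(\cE,\dots,\cE)$ and $V=\sum_jU(r_j)$. The relative coordinates $r_i-r_j$ are orthogonal to $F$, so we obtain the following result.

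\begin{corollary}\label{cor}
Let $U\in\cM(\R^d)$ and let $w\in L^q(\R^d)+C_0(\R^d)$ be real, with $1\le q<\infty$ and $2q>d$. For every $N$ and every $\cE\neq0$, the spectrum of $H_N$ is purely absolutely continuous and equals $\R$. For each $j$ and each $\psi\in\cH^1$,
\[
\|(-i\nabla_j-\cE t)e^{-itH_N}\psi\|=o(t).
\]
If $w$ is even, the same holds on the bosonic and fermionic subspaces.
\end{corollary}

\noindent\emph{Remarks.} 1. The Coulomb potential is allowed for every $d\ge2$.

\noindent 2. Pair potentials of class $\cM$ can be included in $V$. For these, Theorem \ref{main} covers arbitrary masses and charges, provided one charge is nonzero.

\medskip
Let $b=\partial_1V$ and $\cD=\cD(H)=D(H)\cap D(p_1)$. For a real function $a(x_1)$, bounded with all its derivatives, define on $\cD$
\[
H_a=H+iap_1+\tfrac12(a'-a^2).
\]
Formally, $H_a=e^{\omega}He^{-\omega}$ with $\omega'=a$. We write $H_\alpha$ when $a$ is a constant $\alpha$. Theorem \ref{main} will follow from the case $\alpha=0$ of the next statement.

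\begin{proposition}\label{key}
Let $\alpha\ge0$. For every $\epsilon>0$ there is $C$ such that
\begin{equation}\label{P}
|\ip u{bu}|\le\epsilon\|u\|^2+C\|(H_\alpha-E)u\|^2
\qquad\text{for all }u\in\cD,\ E\in\R .
\end{equation}
\end{proposition}

We begin with commutator identities. Since $W$ does not depend on $x_1$,
\begin{equation}\label{trans}
e^{isp_1}He^{-isp_1}=H-fs+V(\cdot+se_1)-V .
\end{equation}
The perturbation on the right is bounded and norm differentiable in $s$. Differentiating at $s=0$, we find that $e^{-itH}$ preserves $D(p_1)$, that
\begin{equation}\label{Heis}
e^{itH}p_1e^{-itH}=p_1+ft-\int_0^te^{isH}be^{-isH}\,ds,
\end{equation}
and that $2\operatorname{Im}\ip{p_1u}{Hu}=\ip u{(f-b)u}$ for $u\in\cD$. In particular $\cD$ is invariant under $e^{-itH}$, hence is a core for $H$. Multiplication by a function $\zeta(x_1)$ which is bounded with all its derivatives preserves $\cD$, and $[H,\zeta]=-i\zeta'p_1-\frac12\zeta''$. This is seen in a spectral representation of $K$.

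\begin{lemma}\label{virial}
For $a\ge0$, $u\in\cD$ and $E\in\R$,
\begin{equation}\label{vir}
2\operatorname{Im}\ip{p_1u}{(H_a-E)u}
=\ip u{(f-b-\tfrac12a''+aa')u}+2\|\sqrt a\,p_1u\|^2 .
\end{equation}
For every $\alpha>0$,
\begin{equation}\label{p1}
\|p_1u\|\le C_\alpha\big(\|u\|+\|(H_\alpha-E)u\|\big).
\end{equation}
If $\alpha\ge\|V\|_\infty^2/f+\frac12$, then $f\|u\|^2\le2\|(H_\alpha-E)u\|^2$.
\end{lemma}

\begin{proof}
For real $g(x_1)$ we have $2\operatorname{Im}\ip{p_1u}{gu}=-\ip u{g'u}$. This gives \eqref{vir}, and \eqref{p1} follows by the Cauchy--Schwarz inequality. Integration by parts gives
\[
|\ip u{bu}|\le2\|V\|_\infty\|u\|\,\|p_1u\|\le\tfrac f2\|u\|^2+\tfrac2f\|V\|_\infty^2\|p_1u\|^2 .
\]
For the stated $\alpha$, \eqref{vir} therefore yields $\frac f2\|u\|^2+\|p_1u\|^2\le2\|p_1u\|\,\|(H_\alpha-E)u\|$. The last claim follows.
\end{proof}

The next two lemmas let us pass to smooth potentials. Let $V\m$ be the convolution of $V$ with a standard mollifier at scale $1/m$. Choose real $w_l\m\in C_c^\infty(X_l)$ tending to $w_l$ in the norm $\|\cdot\|_l$ of $L^{q_l}+L^\infty$. The corresponding objects are denoted by $W\m$, $K\m$, $H\m$, $b\m$, and we put $Q\m=V\m+W\m$. Note that $\|b\m\|_\infty\le\|b\|_\infty$.

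\begin{lemma}\label{approx}
As $m\to\infty$,
\[
\delta_m:=\|b-b\m\|_\infty+\sup_{|t|\le1}\|e^{-itH}-e^{-itH\m}\|\to0 .
\]
\end{lemma}

\begin{proof}
Let $K_0=\frac12p_y^2$, $g\in L^{q_l}(X_l)$, $G=|g(\pi_ly)|^{1/2}$ and $\nu=1-\dim X_l/(2q_l)>0$. The free dispersive estimate in $X_l$ and H\"older's inequality give $\|Ge^{-itK_0}G\|\le C|t|^{\nu-1}\|g\|_{q_l}$. Integrating against $\frac12e^{-s|t|+iEt}$, we get
\[
\big\|G\,s\big((K_0-E)^2+s^2\big)^{-1}G\big\|\le Cs^{-\nu}\|g\|_{q_l}.
\]
Let $\tau\ge1$ and $\Lambda=|K_0-E+i\tau|$. Summing over $s=2^j\tau$, $j\ge0$, gives $\|G\Lambda^{-1/2}\|^2\le C\tau^{-\nu}\|g\|_l$ for all $E$. The same bound is obvious for bounded $g$, so it holds for all $g\in L^{q_l}+L^\infty$.

Fix $\tau$ so that $\|\Lambda^{-1/2}W\Lambda^{-1/2}\|\le\frac12$ for all $E$, and likewise for every $W\m$. A Neumann series then gives
\[
\sup_E\|G(K-E\pm i\tau)^{-1}G\|\le c:=C\|g\|_l .
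\]
We deduce the local smoothing bound
\begin{equation}\label{kato}
\int_{-1}^1\|Ge^{-itK}u\|^2\,dt\le C\|g\|_l\|u\|^2 .
\end{equation}
By monotone convergence we may assume $G$ bounded. For $\phi\in C_c((-1,1);L^2)$ put $v(t)=\int_{-\infty}^te^{-(t-s)(\tau+iK)}G\phi(s)\,ds$. By Plancherel's theorem, $\|Gv\|_{L^2_t}\le c\|\phi\|_{L^2_t}$. Since $\frac d{dt}\|v\|^2\le2\operatorname{Re}\ip{Gv}\phi$, we have $\|v(1)\|^2\le2c\|\phi\|_{L^2_t}^2$, which is dual to \eqref{kato}.

The same bound holds for $K\m$, uniformly in $m$. Apply both with $g=w_l-w_l\m$ in the weak form of Duhamel's formula. This gives
\[
\sup_{|t|\le1}\|e^{-itK}-e^{-itK\m}\|\le C\sum_l\|w_l-w_l\m\|_l\to0 .
\]
Now tensor with $e^{-ith}$ and add $V$, $V\m$ by the Dyson series. Since $V\m\to V$ and $b\m\to b$ uniformly, the lemma follows.
\end{proof}

\begin{lemma}\label{transfer}
Let $H',H''$ be the operators $H,H\m$ in either order. There is a contraction $S$ mapping $\cD(H')$ into $\cD(H'')$ such that $\|S-1\|\le\delta_m$ and
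\[
\|(H''_\alpha-E)Su\|\le\|(H'_\alpha-E)u\|+C\delta_m\|u\| .
\]
The constant depends only on $\alpha$ and $\|b\|_\infty$.
\end{lemma}

\begin{proof}
Put $Z(t)=e^{itH''}e^{-itH'}$ and $S=\int_0^1Z(t)\,dt$. Differentiating $Z$ weakly shows that $SD(H')\subset D(H'')$ and $H''S-SH'=-i(Z(1)-1)$. This operator has norm at most $\delta_m$. Let $b',b''$ be the functions $b,b\m$ in the corresponding order. By \eqref{Heis},
\[
[p_1,Z(t)]=e^{itH''}\int_0^t\big(e^{-isH''}b''e^{isH''}-e^{-isH'}b'e^{isH'}\big)\,ds\;e^{-itH'} .
\]
Hence $\|[p_1,S]\|\le(2\|b\|_\infty+1)\delta_m$.
\end{proof}

We next localize approximate solutions in momentum.

\begin{lemma}\label{select}
Let $\alpha\ge0$ and $\eta>0$. There is $\kappa>0$ such that for every sufficiently large $m$ there is $\rho\ge1$ with the following property. Suppose that a unit vector $u\in\cD$, an energy $E$ and a Borel set $\Omega\subset\R^n$ satisfy
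\[
\|(H_\alpha-E)u\|\le\kappa,\qquad\|1_{\{p\notin\Omega\}}u\|\le\kappa .
\]
Then there is a unit vector $\psi\in\cD(H\m)$, with Fourier transform supported in a ball of radius $\rho$ that meets $\Omega$, such that
\[
\|(H\m_\alpha-E)\psi\|\le\eta,\qquad|\ip\psi{b\m\psi}|\ge|\ip u{bu}|-\eta .
\]
\end{lemma}

\begin{proof}
Take a real $\chi\in C_c^\infty(\{|\xi|<1\})$ with $\int\chi^2=1$, and put $\chi_\xi=\rho^{-n/2}\chi((p-\xi)/\rho)$. Then $\int\chi_\xi^2\,d\xi=1$. Let $k$ be the convolution kernel of $\chi(p)$. For a Lipschitz function $g$, Plancherel's theorem in $\xi$ gives
\begin{align*}
\int\|[g,\chi_\xi]v\|^2d\xi
&=(2\pi)^n\!\iint\rho^n|k(\rho x')|^2|g(x)-g(x-x')|^2|v(x-x')|^2dx'dx\\
&\le C\rho^{-2}\operatorname{Lip}(g)^2\|v\|^2 .
\end{align*}
We use this for $g=Q\m-F\cdot x$ and for $g=b\m$.

Let $\psi_\xi=\chi_\xi Su\in\cD(H\m)$, with $S$ from Lemma \ref{transfer}. Let $\Omega'$ be the set of $\xi$ for which the open ball of radius $\rho$ about $\xi$ meets $\Omega$. Then $\int_{\xi\notin\Omega'}\|\psi_\xi\|^2d\xi\le(\kappa+\delta_m)^2$. Write $\ip u{bu}=\sigma\mu$ with $\sigma=\pm1$, $\mu\ge0$, and set $\lambda=(\|b\|_\infty+\eta)/\eta^2$. The preceding estimates give
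\begin{multline*}
\int_{\Omega'}\Big(\sigma\ip{\psi_\xi}{b\m\psi_\xi}-(\mu-\eta)\|\psi_\xi\|^2-\lambda\|(H_\alpha\m-E)\psi_\xi\|^2\Big)d\xi\\
\ge\eta-C(\kappa+\delta_m)-C_m\rho^{-1},
\end{multline*}
where $C$ is independent of $m$ and $\rho$. Choose $\kappa$, then $m$, then $\rho$ so that the right side is positive. The integrand is then positive at some $\xi\in\Omega'$, and $\psi=\psi_\xi/\|\psi_\xi\|$ has the required properties.
\end{proof}

By an \emph{$\alpha$-sequence} we mean unit vectors $u_k\in\cD$ together with energies $E_k$ such that $\|(H_\alpha-E_k)u_k\|\to0$. We prove Proposition \ref{key} by induction on $n$. \emph{In Lemmas \ref{fast}--\ref{none} we assume that it holds in dimension $n-1$.} For $n=1$ nothing is assumed. The induction hypothesis enters through the following lemma.

\begin{lemma}\label{fast}
If an $\alpha$-sequence satisfies $\|1_{\{|p|\le R\}}u_k\|\to0$ for every $R$, then $\ip{u_k}{bu_k}\to0$.
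\end{lemma}

\begin{proof}
Suppose, after passing to a subsequence, that $|\ip{u_k}{bu_k}|\ge4\epsilon>0$.

\emph{Step 1: selecting a direction.} For each $j$ apply Lemma \ref{select} with $\eta=1/j$, some $m_j\ge j$, the corresponding $\rho_j$, the set $\Omega=\{|\xi|>j\rho_j\}$, and $u=u_k$ for $k$ large. The resulting vectors have momenta in balls with centers $\xi_j$ and radii $\rho_j$, where $|\xi_j|\ge(j-1)\rho_j$. Along a subsequence, $\xi_j/|\xi_j|$ converges to some $\theta$. Return to $H$ by Lemma \ref{transfer} and normalize. We obtain a new $\alpha$-sequence, again denoted $u_k$, such that $|\ip{u_k}{bu_k}|\ge3\epsilon$ and $\|1_{\{p\notin\Omega_r\}}u_k\|\to0$ for every $r$, where
\[
\Omega_r=\big\{\xi:\ |\xi|>r,\ \big|\xi/|\xi|-\theta\big|<1/r\big\}.
\]
If $\alpha>0$, then $\|p_1u_k\|$ is bounded by \eqref{p1}, and hence $\theta\perp F$.

\emph{Step 2: the averaged operator.} Put
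\[
V_\theta(x)=\lim_{L\to\infty}\frac1L\int_0^L\big(V(x+s\theta)-V(s\theta)\big)ds,
\qquad W_\theta=\sum_{l:\ \pi_l\theta=0}w_l\circ\pi_l .
\]
The limit exists because the gradients converge uniformly. Both functions are constant along $\theta$. Also $V_\theta\in\cM$, since it is bounded and $\nabla V_\theta$ is a uniform limit of averages of translates of $\nabla V$. Let $H^\theta$ be the operator with potentials $V_\theta,W_\theta$ and field $F$, and let $b_\theta=\partial_1V_\theta$.

We claim that Proposition \ref{key} holds for $H^\theta$ at the given $\alpha$. Let $F'$ be the projection of $F$ onto $\theta^\perp$. If $F'=0$, then $b_\theta=0$ and there is nothing to prove. Otherwise $H^\theta=h_\theta\otimes1+1\otimes H'$, where $h_\theta$ is a self-adjoint operator in the variable along $\theta$, and $H'$ is an operator of our class on $\theta^\perp$ with field $F'$. Moreover, $b_\theta$ is $|F'|/f$ times the derivative of $V_\theta$ in the direction of $F'$. If $\alpha>0$, then $F'=F$ and $H^\theta_\alpha=h_\theta\otimes1+1\otimes H'_\alpha$. If $\alpha=0$, the inequality \eqref{P} for $H'$ extends to $D(H')$ by density. In either case, \eqref{P} for $H'$ is uniform in $E$, so we can integrate it in a spectral representation of $h_\theta$. This proves the claim.

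Let $H^{\theta,m}$ be the smooth approximant of $H^\theta$, built from the same mollifier and the same $w_l\m$. Denote its potential by $Q_\theta\m$, and put $b_\theta\m=\partial_1Q_\theta\m$. By the claim and Lemma \ref{transfer}, there is $C_0$ such that $H^{\theta,m}$ satisfies \eqref{P} with constants $\epsilon$, $C_0$ for all large $m$. Taking Fourier transforms in $t$, we get
\begin{equation}\label{st}
\Big|\int\ip{\Psi}{b_\theta\m\Psi}\,dt\Big|\le\epsilon\|\Psi\|^2+C_0\|(-i\partial_t+H_\alpha^{\theta,m})\Psi\|^2
\end{equation}
for smooth compactly supported $\Psi:\R\to\cD(H^{\theta,m})$. The norms are those of $L^2(\R^{1+n})$.

\emph{Step 3: removing the fast oscillation.} Fix $0<\eta<\epsilon$ with $4C_0\eta^2<\epsilon/2$. Then fix $m$ and $\rho$ as in Lemma \ref{select}, with $m$ so large that \eqref{st} holds. Apply that lemma with $\Omega=\Omega_r$ and let $r\to\infty$. We obtain unit vectors $\psi$, energies $E$ and points $\xi$, all depending on $r$, such that $|\xi|\to\infty$, $\xi/|\xi|\to\theta$, and
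\[
\|(p-\xi)\psi\|\le\rho,\qquad\|(H_\alpha\m-E)\psi\|\le\eta,\qquad|\ip\psi{b\m\psi}|\ge2\epsilon .
\]
Each $\psi$ has compact Fourier support, so it lies in $D(x_1)$ and in every $\cH^s$. Fix $\phi\in C_c^\infty(\R)$ with $\|\phi\|=1$ and $\|\phi'\|\le\eta$. The function $\Psi_0=\phi(t)e^{-iEt}\psi$ satisfies $\|(-i\partial_t+H_\alpha\m)\Psi_0\|\le2\eta$.

Let $g=Q\m-Q_\theta\m$ and
\[
\Theta(t,x)=\int_0^tg(x-s\xi)\,ds,\qquad\text{so that}\qquad(\partial_t+\xi\cdot\nabla)\Theta=g .
\]
The gradient of $g$ has uniform mean zero in the direction $\theta$. So do the higher derivatives of $g$, being uniform limits of difference quotients. It follows that
\begin{equation}\label{small}
\sup_{t\in\operatorname{supp}\phi}\ \sup_x|\partial_x^\beta\Theta(t,x)|\to0\qquad(|\beta|\ge1,\ r\to\infty).
\end{equation}
Indeed, choose $L$ so that the averages of $\partial^\beta g$ over all segments of length $L$ parallel to $\theta$ are small. By uniform continuity, so are its averages over segments of length $L$ parallel to $\xi$, for large $r$. Cut the path of integration into such segments. The remaining piece contributes $O(L/|\xi|)$.

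A direct computation gives
\begin{multline*}
e^{-i\Theta}(-i\partial_t+H_\alpha^{\theta,m})e^{i\Theta}\\
=-i\partial_t+H_\alpha\m+\nabla\Theta\cdot(p-\xi)+\tfrac12|\nabla\Theta|^2-\tfrac i2\Delta\Theta+i\alpha\,\partial_1\Theta .
\end{multline*}
By \eqref{small}, the last four terms applied to $\Psi_0$ tend to zero. Thus \eqref{st} with $\Psi=e^{i\Theta}\Psi_0$ yields
\[
|\ip\psi{b_\theta\m\psi}|\le\epsilon+4C_0\eta^2+o(1)\le\tfrac32\epsilon+o(1).
\]
On the other hand,
\[
b\m-b_\theta\m=\partial_1g=i[-i\partial_t+H\m,\partial_1\Theta]-\nabla\partial_1\Theta\cdot(p-\xi)+\tfrac i2\Delta\partial_1\Theta .
\]
The norm $\|(-i\partial_t+H\m)\Psi_0\|$ stays bounded, by \eqref{p1} if $\alpha>0$. Taking the expectation in $\Psi_0$ and using \eqref{small}, we get $\ip\psi{(b\m-b_\theta\m)\psi}\to0$. This contradicts $|\ip\psi{b\m\psi}|\ge2\epsilon$.
\end{proof}

For a given energy $E$ we write $z=x_1+E/f$, so that $H-E=\frac12p_1^2-fz+K+V$. Along a sequence, $z$ is always formed with $E_k$. Slow states lie in a slab where $z$ is bounded, and this gives the following estimate.

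\begin{lemma}\label{slab}
For $\alpha\ge0$ and $\epsilon>0$ there are $C$ and $R$ such that, for all $u\in\cD$ and $E\in\R$,
\[
|\ip u{bu}|\le\epsilon\|u\|^2+C\|(H_\alpha-E)u\|^2+C\|1_{\{|z|\le R\}}u\|^2 .
\]
\end{lemma}

\begin{proof}
Otherwise there is an $\alpha$-sequence with $|\ip{u_k}{bu_k}|\ge\epsilon$ and $\|1_{\{|z|\le k\}}u_k\|\to0$. By Lemma \ref{fast}, we get a contradiction if $\chi(p)u_k\to0$ for every $\chi\in C_c^\infty(\R^n)$.

Fix $m$ and let $v_k=Su_k\in\cD(H\m)$. The vectors
\[
fz\chi(p)v_k=f[x_1,\chi(p)]v_k+\chi(p)\big(\tfrac12p^2+i\alpha p_1-\tfrac12\alpha^2+Q\m-(H_\alpha\m-E_k)\big)v_k
\]
are bounded in $k$. Hence $\|1_{\{|z|>L\}}\chi(p)u_k\|\le C_m/L+C\delta_m$. For fixed $L$ we also have $\|1_{\{|z|\le L\}}\chi(p)u_k\|\to0$, since $\chi(p)$ is convolution with an integrable function. Let $k$, then $L$, then $m$ tend to infinity.
\end{proof}

To remove the last term in Lemma \ref{slab}, we need an estimate for weights whose exponent varies slightly.

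\begin{lemma}\label{weights}
For every $\beta\ge0$ there are $\gamma>0$, $R$ and $C$ with the following property. Let $a=a(z)\ge0$ satisfy $|a-\beta|,|a'|,|a''|\le\gamma$, and let $v_k\in\cD$ be a bounded sequence with
\[
(1+\|p_1v_k\|)\,\|(H_a-E_k)v_k\|\to0 .
\]
Then $\|v_k\|^2+\|\sqrt a\,p_1v_k\|^2\le C\|1_{\{|z|\le R\}}v_k\|^2+o(1)$.
\end{lemma}

\begin{proof}
We take $\gamma\le1$, and also $\gamma\le\beta/2$ if $\beta>0$. Then $(a-\beta)^2\le\gamma a$. All constants below are independent of $\gamma$. By \eqref{vir},
\begin{equation}\label{vir2}
\ip{v_k}{(f-b)v_k}+2\|\sqrt a\,p_1v_k\|^2\le C\gamma\|v_k\|^2+o(1).
\end{equation}
In particular, $\|\sqrt a\,p_1v_k\|^2\le C\|v_k\|^2+o(1)$. Since $H_a-H_\beta$ equals $i(a-\beta)p_1$ plus a function of size $O(\gamma)$, it follows that
\[
\|(H_\beta-E_k)v_k\|^2\le C\gamma\|v_k\|^2+o(1).
\]
Insert this into Lemma \ref{slab}, taken at $\beta$ with $\epsilon=f/2$, and use \eqref{vir2} once more. We get
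\[
\tfrac f2\|v_k\|^2\le C\gamma\|v_k\|^2+C\|1_{\{|z|\le R\}}v_k\|^2+o(1),
\]
and it remains to take $\gamma$ small.
\end{proof}

\begin{lemma}\label{none}
For every $\alpha\ge0$, every $\alpha$-sequence and every $R$, we have $\|1_{\{|z|\le R\}}u_k\|\to0$.
\end{lemma}

\begin{proof}
Call $\alpha$ \emph{exceptional} if there are an $\alpha$-sequence and $R_0,c>0$ with $\|1_{\{|z|\le R_0\}}u_k\|\ge c$ for all $k$. We must show that no $\alpha$ is exceptional. Fix a smooth nonincreasing $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

First we show that for exceptional $\alpha$ the sequence can be chosen so that
\begin{equation}\label{good}
(1+\|p_1u_k\|)\,\|(H_\alpha-E_k)u_k\|\to0 .
\end{equation}
For $\alpha>0$ this is automatic, by \eqref{p1}. Let $\alpha=0$, $\|u\|=1$ and $\delta=\|(H-E)u\|\le1$. Suppose that $L\ge1$ and that $\zeta(z)$ is a smooth cutoff supported in $z\le4L$, with $0\le\zeta\le1$ and $|\zeta'|\le C$. Since $K+V$ is bounded below,
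\begin{align*}
\operatorname{Re}\ip{\zeta^2u}{(H-E)u}&=\ip{\zeta u}{(H-E)\zeta u}-\tfrac12\|\zeta'u\|^2\\
&\ge\tfrac12\|p_1\zeta u\|^2-CL\|\zeta u\|^2-C .
\end{align*}
Thus $\|p_1\zeta u\|^2\le C(1+L\|\zeta u\|^2)$.

Given an integer $J$, choose $L=8^j$ with $J<j\le2J$ such that $\|1_{\{L/2\le z\le4L\}}u\|^2\le1/J$. Put $\tilde u=\chi(z/L)u$. Apply the last bound with $\zeta=\chi(z/L)$, and then with a cutoff supported in $[L/2,4L]$ and equal to $1$ on $[L,2L]$. This gives
\[
\|p_1\tilde u\|\le C\sqrt L,\qquad\|(H-E)\tilde u\|\le\delta+CL^{-1}+C(LJ)^{-1/2}.
\]
Do this for $u=u_k$, with $J\to\infty$ so slowly that $8^J\delta\to0$. For large $k$ the cutoff does not change $u_k$ on $|z|\le R_0$. After normalization, the new sequence satisfies \eqref{good}.

Now suppose that exceptional values exist. They form a bounded set by the last claim of Lemma \ref{virial}. Let $\beta$ be their supremum, and take $\gamma$, $R$ from Lemma \ref{weights}. Choose an exceptional $\alpha\ge\beta-\gamma/2$, with a sequence satisfying \eqref{good}, and put $\alpha'=\beta+\gamma/2$. For large $L$ define
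\[
a(z)=\alpha+(\alpha'-\alpha)\chi(z/L),\qquad v_k=\exp\Big(\int_0^z(a(s)-\alpha)\,ds\Big)u_k .
\]
For fixed $L$ the exponential factor is bounded with all its derivatives, and $(H_a-E_k)v_k$ equals this factor times $(H_\alpha-E_k)u_k$. So Lemma \ref{weights} applies. On $|z|\le R$ the factor is at most $e^{\gamma R}$, and on $z\le L$ we have $a=\alpha'>0$. Therefore
\[
\limsup_{k\to\infty}\big(\|v_k\|+\|1_{\{z\le L\}}p_1v_k\|\big)\le C_1,
\]
with $C_1$ independent of $L$. The vectors $\tilde v_k=\chi(2z/L)v_k$ are supported where $a=\alpha'$. Commuting the cutoff through $H_{\alpha'}$, we find
\[
\limsup_{k\to\infty}\|(H_{\alpha'}-E_k)\tilde v_k\|\le CC_1/L .
\]
Also $\limsup_k\|\tilde v_k\|\le C_1$ and $\|1_{\{|z|\le R_0\}}\tilde v_k\|\ge ce^{-\gamma R_0}$. A diagonal sequence with $L\to\infty$ shows that $\alpha'$ is exceptional. This is impossible, since $\alpha'>\beta$.
\end{proof}

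\begin{proof}[Proof of Proposition \ref{key}]
If \eqref{P} fails for some $\alpha$ and $\epsilon$, there is an $\alpha$-sequence with $|\ip{u_k}{bu_k}|\ge\epsilon$. This contradicts Lemma \ref{slab}, taken with $\epsilon/2$, together with Lemma \ref{none}. The induction is complete.
\end{proof}

We will use Mourre's theorem \cite{Mo} in the following form, which requires no spectral gap (Sahbani \cite{Sa1}; see also \cite[Chapter 7]{ABG}). Let $H$ and $A$ be self-adjoint, and let $s\mapsto e^{isA}(H+i)^{-1}e^{-isA}$ be norm differentiable with H\"older continuous derivative. If $1_I(H)\,i[H,A]\,1_I(H)\ge c\,1_I(H)$ for a bounded open interval $I$ and some $c>0$, then the spectrum of $H$ in $I$ is purely absolutely continuous.

\begin{proof}[Proof of Theorem \ref{main}]
For $\alpha=0$, the inequality \eqref{P} extends to $D(H)$. Take $A=p_1$, so that $i[H,A]=f-b$. The regularity hypothesis follows from \eqref{trans} and the H\"older continuity of $b$. By \eqref{P} with $\epsilon=f/4$, the positivity hypothesis holds with $c=f/2$ on every sufficiently short interval. So the spectrum is purely absolutely continuous.

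Suppose that a real $\lambda$ is not in the spectrum. Let $E$ be a nearest point of the spectrum, and let $u_k$ be a Weyl sequence at $E$. Put $\mu=(E-\lambda)^{-1}$ and $R(s)=e^{isp_1}(H-\lambda)^{-1}e^{-isp_1}$, so that $\|R(s)\|=|\mu|$. By \eqref{trans}, $R'(0)=R(0)(f-b)R(0)$, and by \eqref{P}, $\ip{u_k}{bu_k}\to0$. Hence
\[
\limsup_{k\to\infty}\big|\ip{u_k}{R(s)u_k}-\mu-sf\mu^2\big|=o(s).
\]
For small $s$ of the sign of $\mu$ this contradicts $\|R(s)\|=|\mu|$. Thus the spectrum is $\R$. The argument works in any nonzero subspace that reduces both $H$ and $p_1$, which gives the last claim of Corollary \ref{cor}.

Since $H$ commutes with complex conjugation, it suffices to prove \eqref{N1} and \eqref{N2} for $t\to+\infty$. Let $\psi\in D(H)$ be a unit vector, let $\psi_t=e^{-itH}\psi$, and let $\phi\in C_c^\infty(0,1)$ with $0\le\phi\le1$. Apply \eqref{P} to the Fourier transform in $t$ of $\phi(t/T)\psi_t$. This gives
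\[
\Big|\frac1T\int\phi(t/T)^2\ip{\psi_t}{b\psi_t}\,dt\Big|\le\epsilon+CT^{-2}\|\phi'\|^2,
\]
uniformly in $\psi$. Choosing $\phi^2$ close to $1$ in $L^1(0,1)$, we obtain
\begin{equation}\label{mean}
\Big\|\int_0^Te^{itH}be^{-itH}\,dt\Big\|=o(T).
\end{equation}
By \eqref{Heis}, this is \eqref{N1}.

For \eqref{N2} we pass to the accelerated frame of \cite{AH}. Put
\[
\cT(t)=e^{-if^2t^3/6}e^{iftx_1}e^{-ift^2p_1/2},\qquad\varphi(t)=\cT(t)^{-1}\psi_t .
\]
Then $\|(p-Ft)\psi_t\|=\|p\varphi(t)\|$, and
\[
i\dot\varphi=K(t)\varphi,\qquad K(t)=\tfrac12p^2+W+V(x+\tfrac12Ft^2).
\]
The time dependent term is bounded and norm continuously differentiable. So the domain of $K(0)$ is preserved, and
\[
\ip{\varphi(t)}{K(t)\varphi(t)}=\ip\psi{K(0)\psi}+\int_0^tfs\,\ip{\psi_s}{b\psi_s}\,ds .
\]
This identity extends by density to the form domain $\cH^1$. By \eqref{mean} and an integration by parts, the integral is $o(t^2)$. Since $K(t)\ge\frac14p^2-C$, we obtain \eqref{N2}.
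\end{proof}

\section{The case of a smooth periodic background}

Theorem \ref{main} shows that the kinetic energy in the accelerated frame is $o(t^2)$. This is just enough to start a perturbation argument which determines the asymptotic dynamics completely.

Let $U$ be smooth and periodic, with dual lattice $\Gamma^*$ and Fourier coefficients $U_k$. Assume that for some $c,\nu>0$
\begin{equation}\label{dioph}
|k\cdot\cE|\ge c|k|^{-\nu}\qquad\text{for all }k\in\Gamma^*\text{ with }k\cdot\cE\ne0 .
\end{equation}
This holds for almost every $\cE$, and for every $\cE$ parallel to a lattice vector. In particular, it always holds when $d=1$. Let $\bar U=\sum_{k\cdot\cE=0}U_ke^{ik\cdot r}$ be the average of $U$ along the field, and let $\bar H_N$ be the operator \eqref{HN} with $\bar U$ in place of $U$.

\begin{theorem}\label{AC}
Let $U$ be smooth and periodic, and let $\cE\neq0$ satisfy \eqref{dioph}. Let $w$ be a Lipschitz function vanishing at infinity, plus a multiple of $|r|^{-1}$ if $d\ge3$. Then the strong limits
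\[
\lim_{t\to\pm\infty}e^{itH_N}e^{-it\bar H_N}
\]
exist and are unitary on $L^2(\R^{dN})$.
\end{theorem}

\noindent\emph{Remark.} For almost every $\cE$, and always if $d=1$, the function $\bar U$ is constant. Then $\bar H_N$ is the sum of a free Stark operator for the center of mass and the usual $N$-body Hamiltonian of the relative motion. So whenever asymptotic completeness is known for the latter, as for the short range potentials of \cite{SS} and the Coulomb potential \cite{De}, it holds for $H_N$ with the same channels.

\begin{proof}
We consider $t\to+\infty$ and keep the notation of Section 1. Put $\bar V=\sum_j\bar U(r_j)$ and $\bar K=\frac12p^2+\bar V+W$. Adding a constant to $U$, we may assume $\bar K\ge1$. By Hardy's inequality, $W$ is bounded from $\cH^1$ to $L^2$, so $D(\bar K)=\cH^2$. We have $e^{-it\bar H_N}=\cT(t)e^{-it\bar K}$. For a unit vector $\psi\in\cH^2$, the function $\varphi(t)=\cT(t)^{-1}e^{-itH_N}\psi$ lies in $C(\R;\cH^2)\cap C^1(\R;L^2)$ and solves
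\[
i\dot\varphi=(\bar K+\tilde V(t))\varphi,\qquad\tilde V(t)=\sum_j(U-\bar U)(r_j+\tfrac12\cE t^2).
\]

As in \cite{Je}, we write the perturbation as a second derivative along the field. By \eqref{dioph}, $U-\bar U=(\cE\cdot\nabla)^2G$ with $G$ real, smooth and periodic. For $t\ge1$ put
\[
B(t,x)=t^{-2}\sum_jG(r_j+\tfrac12\cE t^2),\qquad A=\partial_tB .
\]
Then $B=O(t^{-2})$ and $A=O(t^{-1})$, together with all $x$-derivatives, and $\partial_tA=\tilde V+O(t^{-2})$. Write $D_A=\frac12(p\cdot\nabla A+\nabla A\cdot p)$ and define $D_B$ likewise, so that $\dot D_B=D_A$. The function $v=e^{iA}\varphi$ satisfies
\begin{equation}\label{v}
i\dot v=(\bar K-D_A+\varrho)v,\qquad\|\varrho(t)\|_\infty\le Ct^{-2}.
\end{equation}

As a form on $\cH^2$, we have $i[\bar K,D_B]=M=M_1+M_2$, where
\[
M_1=i[\tfrac12p^2,D_B],\qquad M_2=-\nabla B\cdot\nabla(\bar V+W).
\]
The operator $M_1$ is of second order, with smooth coefficients of size $O(t^{-2})$. In $M_2$, the function $\nabla w(r_i-r_j)$ is multiplied by
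\[
t^{-2}\big(\nabla G(r_i+\tfrac12\cE t^2)-\nabla G(r_j+\tfrac12\cE t^2)\big)=O\big(t^{-2}\min(1,|r_i-r_j|)\big).
\]
This cancels one power of the singularity, and Hardy's inequality gives
\begin{equation}\label{M}
\|M_1u\|\le Ct^{-2}\|u\|_{\cH^2},\qquad\|M_2u\|\le Ct^{-2}\|u\|_{\cH^1}.
\end{equation}

Let $g\in\cH^2$ and $g_t=e^{-it\bar K}g$. By \eqref{v}, the terms linear in $D_A$ that do not contain $D_B$ cancel in the following derivative:
\[
\frac d{dt}\ip{g_t}{(1-iD_B)v}=-i\ip{g_t}{\varrho v}-i\ip{Mg_t}v+\ip{(D_A-\varrho)D_Bg_t}v .
\]
The right side and $\ip{g_t}{D_Bv}$ are both $O(t^{-2}\|\bar Kg\|)$. Define unitary operators by $Y(t)\psi=e^{it\bar K}v(t)$. We have shown that
\begin{equation}\label{cook}
\bar K^{-1}Y(t)\quad\text{converges in operator norm as }t\to\infty .
\end{equation}

It remains to show that no mass escapes to infinite energy. For $\lambda\ge1$ put $\Phi=(1+\bar K/\lambda^2)^{-1}$. The norm of $\Phi$ from $L^2$ to $\cH^j$ is at most $C\lambda^j$ for $j=0,1,2$. Let
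\[
\Xi(t)=i[D_B,\Phi]=\lambda^{-2}\Phi M\Phi .
\]
Then $\dot\Xi=i[D_A,\Phi]$, so \eqref{v} gives
\[
\frac d{dt}\ip v{(\Phi+\Xi)v}=\ip v{i[\bar K-D_A+\varrho,\Xi]v}+O(t^{-2}).
\]
By \eqref{M}, $\|\Xi\|\le Ct^{-2}$ and $\|D_A\Xi\|\le C\lambda t^{-3}$. To estimate $[\bar K,\Xi]=\lambda^{-2}\Phi[\bar K,M]\Phi$, split $[\bar K,M]$ into three forms:
\[
[\tfrac12p^2,M_1],\qquad[\bar V+W,M_1],\qquad[\bar K,M_2].
\]
The first is a differential operator of third order with coefficients $O(t^{-2})$. In the other two we estimate both products separately, using \eqref{M}. Each of the three forms, evaluated at $u\in\cH^2$, is thus at most $Ct^{-2}\|u\|_{\cH^2}\|u\|_{\cH^1}$. Hence $\|[\bar K,\Xi]\|\le C\lambda t^{-2}$. Integrating, and using $1-\Phi\le\bar K/\lambda^2$, we obtain for $t\ge t_0\ge1$
\[
\ip{v(t)}{(1-\Phi)v(t)}\le\lambda^{-2}\ip{v(t_0)}{\bar Kv(t_0)}+C\lambda/t_0,
\]
with $C$ independent of $\lambda$ and $t_0$.

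Given $\epsilon>0$, take $\lambda=\epsilon t_0$. By \eqref{N2}, $\ip{v(t_0)}{\bar Kv(t_0)}=o(t_0^2)$. So the right side is at most $(C+1)\epsilon$ for large $t_0$. Since $1_{\{\bar K>\lambda^2\}}\le2(1-\Phi)$, we conclude that
\[
\lim_{\mu\to\infty}\ \limsup_{t\to\infty}\|1_{\{\bar K>\mu\}}Y(t)\psi\|=0 .
\]
Together with \eqref{cook}, this shows that $Y(t)\psi$ converges for $\psi\in\cH^2$, and hence for all $\psi$. By \eqref{cook}, $Y(t)^*$ also converges strongly, first on $D(\bar K)$ and then everywhere. Both limits are therefore unitary. Finally,
\[
\|Y(t)-e^{it\bar H_N}e^{-itH_N}\|=\|e^{iA}-1\|=O(t^{-1}),
\]
which proves the theorem.
\end{proof}

\end{document}
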